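\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\textbf{Remark}}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eK}{\mathsf{K}}
\newcommand{\eE}{\mathsf{E}}
\newcommand{\zb}{\bar z}

\begin{document}

\title{Stability of the sinh-Poisson dipole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sinh-Poisson dipole is an explicit steady solution of the two-dimensional incompressible Euler equations on a rectangular torus. It is a standard model for the final state of decaying turbulence, because it is expected to maximize the entropy introduced by G. Joyce and D. Montgomery in 1973. We solve this maximization problem on every rectangular torus and at every energy. The maximizer is unique up to a translation. It is an explicit shear flow up to a critical energy and the dipole above it, and on the square torus the critical energy is zero. The identification rests on a third-order Jacobi field, which forces every maximizer to separate variables. Combined with compactness of maximizing sequences, it shows that all these states are nonlinearly stable up to a translation, under arbitrary small perturbations of the vorticity in $L^p$.
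\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The sinh-Poisson dipole: Joyce--Montgomery (1973)}\ \\

On the rectangular torus $\T=\R^2/(a\mathbb Z\times b\mathbb Z)$ with $a\ge b>0$, the incompressible Euler equations in vorticity form read
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=(\partial_y,-\partial_x)\,\mathcal G[\omega].
\end{equation}
Here $\omega$ has zero mean, and $\mathcal G[\omega]$ is the zero-mean solution $\phi$ of $-\Delta\phi=\omega$. The kinetic energy is $E[\omega]=\frac12\int|\nabla\mathcal G[\omega]|^2$. Integrals without a domain are taken over $\T$.

Following Onsager \cite{Ons}, Joyce and Montgomery \cite{JM} described a neutral gas of vortices by two probability densities $n=(n_+,n_-)$, one for each sign. Their prediction for the equilibrium at energy $e>0$ is the solution of the problem
\begin{equation}\label{JM}
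\text{maximize}\quad S[n]=-\int\big(n_+\log n_++n_-\log n_-\big)\quad\text{subject to}\quad E[n_+-n_-]=e.
\end{equation}
After the stream function is rescaled and shifted by a constant, the Euler--Lagrange equation becomes the \textit{sinh-Poisson equation}
\begin{equation}\label{SP}
-\Delta\psi=\lambda\sinh\psi,\qquad\lambda>0.
\end{equation}
Each solution of \eqref{SP} gives a steady solution $\omega=\lambda\sinh\psi$ of \eqref{euler}. In 1992, Montgomery, Matthaeus, Stribling, Martinez and Oughton \cite{MMSMO} found that a long simulation of decaying turbulence on the square torus ends in two opposite vortices which obey \eqref{SP} closely.

Equation \eqref{SP} is integrable and has many explicit periodic solutions (see \cite{TCL,KS,GC}). The relevant ones can be written in terms of a pendulum. For $0\le m<1$, let $\Phi_m$ solve
\begin{equation}\label{pend}
\Phi''=-\sin\Phi\cos\Phi,\qquad\Phi(0)=\arcsin\sqrt m,\quad\Phi'(0)=0.
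\end{equation}
Then $\Phi_0\equiv0$. For $m>0$ the period of $\Phi_m$ is $4\eK(m)$, where the complete elliptic integral $\eK$ increases from $\pi/2$ to $\infty$. Given $\kappa>0$ and $m_1,m_2\ge0$ with $m_1+m_2<1$, we define $\psi$ and $\lambda$ by
\begin{equation}\label{sep}
\sinh\frac{\psi(x,y)}2=\tan\big(\Phi_{m_1}(\kappa x)+\Phi_{m_2}(\kappa y)\big),\qquad\lambda=\kappa^2(1-m_1-m_2).
\end{equation}
For $\kappa>2\pi/a$, we fit the periods to the torus by choosing
\begin{equation}\label{fit}
4\eK(m_1)=\kappa a,\qquad 4\eK(m_2)=\max\{\kappa b,\,2\pi\}.
\end{equation}
The sum $m_1+m_2$ is then continuous and strictly increasing in $\kappa$, and it reaches $1$ at a unique $\kappa_*>2\pi/b$. For $2\pi/a<\kappa<\kappa_*$, we write $\psi_\kappa,\lambda_\kappa$ for the solution \eqref{sep}--\eqref{fit}, and we set
\[
\omega_\kappa=\lambda_\kappa\sinh\psi_\kappa,\qquad n^\kappa_\pm=\frac{e^{\pm\psi_\kappa}}{\int e^{\pm\psi_\kappa}}.
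\]
If $\kappa\le2\pi/b$, then $m_2=0$ and $\omega_\kappa$ is a shear flow, called a \textit{bar}. If $\kappa>2\pi/b$, then $\omega_\kappa$ is the \textit{sinh-Poisson dipole}. It has a positive vortex at $(0,0)$ and a negative one at $(a/2,b/2)$. On the square torus the family consists of dipoles only.\\

Two questions arise. Which solution of \eqref{SP} is the maximizer in \eqref{JM}? Is the dipole stable under \eqref{euler}? Yin, Montgomery and Clercx \cite{YMC} compared the entropies of several computed solutions, and the dipole came out ahead in the setting \eqref{JM}. Bouchet and Simonnet \cite{BS} analysed the competition between bars and dipoles at small amplitude. Gurarie and Chow \cite{GC} perturbed a dipole numerically and saw it persist. On the rigorous side, orbital stability is known for the lowest Fourier modes on the torus \cite{WS,WZ,Elg}, which are the zero-amplitude limit of the family above. The existence of maximizers rests on inequalities of Moser--Trudinger type \cite{OS,SW}, and some symmetry and uniqueness results for related sinh-Gordon problems are in \cite{GJM}. As far as we know, the maximizer in \eqref{JM} has not been identified at finite energy, and stability of the dipole has not been proved.

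We answer both questions. The plan is taken from Choi's proof of the stability of Hill's vortex \cite{Choi}: a uniqueness theorem matches the set of maximizers with the orbit of an explicit solution, and compactness turns this match into stability.

\subsection{Main Theorems \ref{thm_stab}, \ref{thm_ent}: stability and maximal entropy}\ \\

\begin{thm}\label{thm_stab}
Let $2\pi/a<\kappa<\kappa_*$ and $1<p<\infty$. For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $\omega_0\in L^\infty(\T)$ has zero mean and
\[
\|\omega_0-\omega_\kappa\|_{L^p}\le\delta,
\]
then the solution $\omega(t)$ of \eqref{euler} with initial data $\omega_0$ satisfies
\[
\inf_{\tau\in\T}\|\omega(\cdot+\tau,t)-\omega_\kappa\|_{L^p}\le\varepsilon\qquad\text{for all }t\in\R.
\]
\end{thm}

The reason for this stability is the following complete solution of \eqref{JM}.

\begin{thm}\label{thm_ent}
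The map $\kappa\mapsto e(\kappa):=E[n^\kappa_+-n^\kappa_-]$ is an increasing bijection from $(2\pi/a,\kappa_*)$ onto $(0,\infty)$. The maximizers of \eqref{JM} at energy $e(\kappa)$ are exactly the translates of $n^\kappa$.

In particular, if $a=b$, the maximizer is a dipole at every energy. If $a>b$, it is a bar for $e\le e(2\pi/b)$ and a dipole for $e>e(2\pi/b)$.
\end{thm}

\begin{rem}
Theorem \ref{thm_stab} imposes no symmetry or sign condition on the perturbation, and $\delta$ does not depend on $\|\omega_0\|_{L^\infty}$. It covers all amplitudes, since $\max\psi_\kappa$ runs from $0$ to $\infty$ along the family. By rescaling time, it also holds for $c\,\omega_\kappa$ with any $c\ne0$.
\end{rem}

\begin{rem}\label{rem_bar}
Formula \eqref{sep} with $4\eK(m_1)=\kappa a$ and $m_2=0$ defines a bar for every $\kappa>2\pi/a$. Theorem \ref{thm_stab} includes those with $\kappa\le2\pi/b$. This range is sharp, in the sense that all the others are linearly unstable (Appendix \ref{app}). Thus the bar loses stability exactly where it stops maximizing the entropy.
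\end{rem}

\begin{rem}
We also solve the problem at fixed negative temperature (Theorem \ref{thm_uniq}), and the two ensembles turn out to be equivalent. A by-product is the inequality
\[
\log\Big(\frac1{ab}\int e^{\psi}\Big)+\log\Big(\frac1{ab}\int e^{-\psi}\Big)\le\frac a{4\pi^2b}\int|\nabla\psi|^2,\qquad\psi\in H^1(\T).
\]
Its constant is optimal, and equality holds only for constant $\psi$. This follows from Theorem \ref{thm_uniq} and Lemma \ref{lem_dual}.
\end{rem}

\begin{rem}
Our proof uses the reflection symmetries of $\T$, so non-rectangular tori remain open. It gives no rate for $\delta$ in terms of $\varepsilon$. We also make no claim that a turbulent flow converges to the maximizer.
\end{rem}

\subsection{Ideas of proof}\ \\

In \cite{Choi}, the maximizers of Friedman--Turkington \cite{FT} are identified through the uniqueness theorem of Amick--Fraenkel \cite{AF}. That theorem uses moving planes to obtain radial symmetry, after which only an O.D.E. is left. On the torus, compactness is easier than in \cite{Choi}, but no uniqueness theorem is available. Reflection arguments show that a maximizer is even and monotone in each variable, and the problem is still two-dimensional after that. Our main task is to find another reduction to an O.D.E.

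It comes from integrability. Put $w=\psi/2$ and $z=x+iy$. For every solution of \eqref{SP}, the function
\[
Y=w_{zzz}-2w_z^3
\]
solves the linearized equation. This Jacobi field belongs to the hierarchy used by Pinkall and Sterling \cite{PS} for tori of constant mean curvature. If $\psi$ is even and monotone in $x$, then $w_x$ is a ground state on a half of the torus, so every Jacobi field that is odd in $x$ is a multiple of $w_x$. The same holds for $y$. Hence $Y$ is a linear combination of $w_x$ and $w_y$. We show that this overdetermined system forces
\[
\arctan(\sinh w)=f(x)+g(y),
\]
and then that $f$ and $g$ solve the pendulum equation. Proving separation by showing that a Jacobi field is trivial goes back to Shiffman \cite{Shi}. Separated solutions of the sinh-Gordon equation were studied in surface theory by Abresch \cite{Abr} and Hauswirth \cite{Hau}.

It remains to choose among the separated solutions. The second variation rules out the zero solution and the bars outside their proper ranges. What is left is the single curve $\kappa\mapsto\psi_\kappa$. An explicit computation shows that the inverse temperature is strictly monotone along it, which gives uniqueness.

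For stability, we split a vorticity into two densities by a pointwise formula. Their masses and entropy are then conserved by \eqref{euler}. So a sequence of solutions starting closer and closer to $\omega_\kappa$ yields a maximizing sequence, whose limit must be a translate of $\omega_\kappa$.

\subsection{Other vortices and steady states}\ \\

Deriving stability from an extremal property is due to Arnold \cite{Arn}. Burton \cite{Bur} developed it for rearrangement classes, and Ellis--Haven--Turkington \cite{EHT} for statistical equilibria. For vortices of one sign, the mean field theory and the equivalence of ensembles were studied in \cite{CLMP}. Among explicit solutions, orbital stability is known for Hill's vortex \cite{Choi}, for the Kelvin--Stuart vortices under co-periodic perturbations \cite{LLZ}, and for the Lamb dipole under odd perturbations \cite{AC,LSZ,ACJQ}. See also \cite{CWW} for energy-maximizing patches in bounded domains and \cite{JQW} for von K\'arm\'an streets.\\

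Section \ref{sec_pre} studies the explicit family. Section \ref{sec_var} states the compactness and uniqueness theorems and deduces Theorems \ref{thm_stab} and \ref{thm_ent} from them. Sections \ref{sec_ex}--\ref{sec_uniq} prove these two theorems.

\section{Preliminaries}\label{sec_pre}

\subsection{The pendulum and elliptic integrals}\ \\

For $0\le m<1$, let
\[
\eK(m)=\int_0^{\pi/2}\frac{d\theta}{\sqrt{1-m\sin^2\theta}},\qquad\eE(m)=\int_0^{\pi/2}\sqrt{1-m\sin^2\theta}\,d\theta,\qquad q(m)=\frac{\eE(m)}{\eK(m)}.
\]
We use the classical identities (see \cite[\S19.4, \S19.7]{DLMF})
\begin{equation}\label{derKE}
\frac{d\eK}{dm}=\frac{\eE-(1-m)\eK}{2m(1-m)},\qquad\frac{d\eE}{dm}=\frac{\eE-\eK}{2m},
\end{equation}
\begin{equation}\label{leg}
\eE(m)\eK(1-m)+\eE(1-m)\eK(m)-\eK(m)\eK(1-m)=\frac\pi2.
\end{equation}
The solution of \eqref{pend} is even and satisfies $(\Phi_m')^2=m-\sin^2\Phi_m$. For $m>0$, the substitution $\sin\Phi_m=\sqrt m\sin\theta$ shows that $\Phi_m'<0$ on $(0,2\eK(m))$, that $\Phi_m'(2\eK(m))=0$, and that the mean of $\cos^2\Phi_m$ over a period is $q(m)$. The last statement also holds for $m=0$. In particular,
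\begin{equation}\label{qlow}
q(m)\ge1-m.
\end{equation}

\subsection{The explicit family revisited}\ \\

For a smooth function $\psi$, we set
\begin{equation}\label{theta}
w=\frac\psi2,\qquad\Theta=\arctan(\sinh w)\in\Big(-\frac\pi2,\frac\pi2\Big).
\end{equation}
Then $\cosh w=\sec\Theta$ and $\nabla w=\sec\Theta\,\nabla\Theta$. Since \eqref{SP} reads $\Delta w+\lambda\sinh w\cosh w=0$, it is equivalent to
\begin{equation}\label{eqtheta}
\Delta\Theta=-P\tan\Theta,\qquad P:=|\nabla\Theta|^2+\lambda.
\end{equation}

\begin{lem}\label{lem_sol}
The pair \eqref{sep} solves \eqref{SP} on $\R^2$. If $\psi$ is periodic on $\T$, then
\begin{equation}\label{rhoform}
\frac\lambda2\int\cosh\psi=\frac{ab\kappa^2}2\sum_{i=1}^2\Big(2q(m_i)+m_i-\frac32\Big).
\end{equation}
\end{lem}

\begin{proof}
Write $f(x)=\Phi_{m_1}(\kappa x)$ and $g(y)=\Phi_{m_2}(\kappa y)$. The condition $m_1+m_2<1$ gives $|f+g|<\pi/2$, so $\psi$ is smooth and $\Theta=f+g$. We compute
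\[
P=\kappa^2(\cos^2f+\cos^2g-1)=\kappa^2\cos\Theta\cos(f-g),\qquad\Delta\Theta=-\kappa^2\sin\Theta\cos(f-g).
\]
This is \eqref{eqtheta}. Multiplying \eqref{eqtheta} by $\tan\Theta$ and integrating gives $\int|\nabla\Theta|^2\sec^2\Theta=\int P\tan^2\Theta$. Therefore
\[
\lambda\int\sec^2\Theta=\int P=ab\kappa^2\big(q(m_1)+q(m_2)-1\big).
\]
Since $\cosh\psi=2\sec^2\Theta-1$, we obtain \eqref{rhoform}.
\end{proof}

The following quantity will be the inverse temperature, up to its sign:
\[
\rho(\kappa):=\frac{\lambda_\kappa}2\int\cosh\psi_\kappa.
\]
Integrating \eqref{SP} gives $\int\sinh\psi_\kappa=0$. Hence
\begin{equation}\label{nkappa}
\int e^{\pm\psi_\kappa}=\frac{2\rho(\kappa)}{\lambda_\kappa},\qquad n_\pm^\kappa=\frac{\lambda_\kappa e^{\pm\psi_\kappa}}{2\rho(\kappa)},\qquad\omega_\kappa=\rho(\kappa)\,(n^\kappa_+-n^\kappa_-).
\end{equation}

\begin{lem}\label{lem_mono}
The map $\kappa\mapsto\rho(\kappa)$ is an increasing bijection from $(2\pi/a,\kappa_*)$ onto $(\rho_0,8\pi)$, where $\rho_0:=2\pi^2b/a$.
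\end{lem}

\begin{proof}
By \eqref{rhoform}, $\rho=\frac{ab}2(R_1+R_2)$ with the continuous functions $R_i(\kappa)=\kappa^2(2q(m_i)+m_i-\frac32)$. We claim that
\begin{equation}\label{Rder}
R_i'(\kappa)=\kappa\,\big(2q(m_i)-1\big)\qquad\text{for }\kappa\ne2\pi/b.
\end{equation}
On the interval where $m_i=0$, we have $R_i=\kappa^2/2$ and the claim is clear. Where $m_i>0$, the number $\kappa$ is a fixed multiple of $\eK(m_i)$. From \eqref{derKE} we get $2\eK\frac{d\eE}{dm}+\eK^2=2(1-m)\eK\frac{d\eK}{dm}$, and so
\[
\frac d{d\eK}\Big(2\eE\eK+\Big(m-\frac32\Big)\eK^2\Big)=2\eE+2(1-m)\eK+(2m-3)\eK=\eK\,(2q-1).
\]
This proves \eqref{Rder}. Together with \eqref{qlow}, it gives
\[
\rho'(\kappa)=ab\kappa\big(q(m_1)+q(m_2)-1\big)\ge ab\kappa\,(1-m_1-m_2)>0.
\]

As $\kappa\to2\pi/a$, both $m_i$ tend to $0$, so $\rho\to\frac{ab}2(2\pi/a)^2=\rho_0$. At $\kappa=\kappa_*$ we have $m_1+m_2=1$ and $ab\kappa^2=16\eK(m_1)\eK(m_2)$. By \eqref{leg}, the limit of $\rho$ there is
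\[
16\,\eK(m_1)\eK(m_2)\big(q(m_1)+q(m_2)-1\big)=8\pi.\qedhere
\]
\end{proof}

\subsection{Elementary inequalities}\ \\

The Moser--Trudinger inequality on a closed surface (see \cite{Fon}) states that
\begin{equation}\label{MT}
\log\int e^v\le\frac1{16\pi}\|\nabla v\|_{L^2}^2+\frac1{ab}\int v+C,\qquad v\in H^1(\T).
\end{equation}
We need the following two-sided form. A sharper version is in \cite{OS,SW}.

\begin{lem}\label{lem_MT}
For $\psi\in H^1(\T)$,
\[
\log\int e^\psi+\log\int e^{-\psi}\le\frac1{16\pi}\|\nabla\psi\|_{L^2}^2+C\big(1+\|\nabla\psi\|_{L^2}\big).
\]
\end{lem}

\begin{proof}
Neither side changes when a constant is added to $\psi$, so we may assume that $0$ is a median of $\psi$. Each of $\psi^\pm=\max\{\pm\psi,0\}$ then vanishes on at least half of $\T$, and Poincar\'e's inequality gives $\int\psi^\pm\le C\|\nabla\psi\|_{L^2}$. Now use $e^{\pm\psi}\le e^{\psi^\pm}$, apply \eqref{MT} to $\psi^+$ and $\psi^-$, and add.
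\end{proof}

Let $n$ be a probability density with $n\log n\in L^1$, and let $\psi\in H^1(\T)$. Jensen's inequality gives the Gibbs inequality
\begin{equation}\label{gibbs}
\int n\psi-\int n\log n\le\log\int e^\psi,
\end{equation}
with equality only for $n=e^\psi/\int e^\psi$. Applied to $|\psi|$, it shows together with \eqref{MT} that $n\in H^{-1}(\T)$. So the energy in \eqref{JM} is finite whenever the entropy is.

\section{Variational problem with compactness and uniqueness}\label{sec_var}

\subsection{Variational setting}\ \\

The admissible class for \eqref{JM} is
\[
\mathcal P=\Big\{n=(n_+,n_-)\ \Big|\ n_\pm\ge0,\ \int n_\pm=1,\ n_\pm\log n_\pm\in L^1(\T)\Big\}.
\]
We remove the energy constraint with a multiplier. For $\rho>0$, let
\[
F_\rho[n]=S[n]+\rho E[n_+-n_-],
\]
and let $\mathcal S_\rho$ be the set of maximizers of $F_\rho$ on $\mathcal P$. This set is invariant under translations.

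\subsection{Theorems \ref{thm_cpt}, \ref{thm_uniq}: compactness and uniqueness of maximizers}\ \\

\begin{thm}[Compactness]\label{thm_cpt}
Let $0<\rho<8\pi$ and $1<p<\infty$. Let $\{n^j\}$ be a bounded sequence of pairs of non-negative functions in $L^p(\T)$ such that
\[
\int n^j_+=\int n^j_-\to1\qquad\text{and}\qquad F_\rho[n^j]\to\sup_{\mathcal P}F_\rho.
\]
Then a subsequence converges weakly in $L^p$ to an element of $\mathcal S_\rho$.
\end{thm}

\begin{thm}[Uniqueness]\label{thm_uniq}\
\begin{enumerate}
\item If $0<\rho\le\rho_0$, then $\mathcal S_\rho$ consists of the uniform pair $n_\pm=1/(ab)$.
\item If $\rho_0<\rho<8\pi$, then $\mathcal S_\rho=\{n^\kappa(\cdot+\tau)\,|\,\tau\in\T\}$, where $\kappa$ is determined by $\rho(\kappa)=\rho$.
\item If $\rho\ge8\pi$, then $\mathcal S_\rho$ is empty.
\end{enumerate}
\end{thm}

These theorems are proved in Sections \ref{sec_cpt} and \ref{sec_uniq}. We first show how they give the main results.

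\subsection{Proof of maximal entropy (Theorem \ref{thm_ent})}\ \\

\begin{proof}[Proof of Theorem \ref{thm_ent}]
By \eqref{nkappa} and \eqref{SP},
\[
e(\kappa)=\frac{\|\nabla\psi_\kappa\|_{L^2}^2}{2\rho(\kappa)^2}=\frac{\lambda_\kappa}{2\rho(\kappa)^2}\int\psi_\kappa\sinh\psi_\kappa.
\]
So $e(\kappa)$ is continuous and tends to $0$ as $\kappa\to2\pi/a$. As $\kappa\to\kappa_*$, we have $\lambda_\kappa\to0$, and hence $\int e^{\pm\psi_\kappa}\to\infty$ by \eqref{nkappa}. Lemma \ref{lem_MT} then gives $e(\kappa)\to\infty$.

Let $\kappa\ne\kappa'$. The pairs $n^\kappa$ and $n^{\kappa'}$ are not translates of each other, because $\psi_\kappa=\frac12\log(n_+^\kappa/n_-^\kappa)$ and $\max\psi_\kappa$ is strictly increasing in $\kappa$. By Theorem \ref{thm_uniq},
\[
F_{\rho(\kappa)}[n^\kappa]>F_{\rho(\kappa)}[n^{\kappa'}],\qquad F_{\rho(\kappa')}[n^{\kappa'}]>F_{\rho(\kappa')}[n^\kappa].
\]
Adding these gives $(\rho(\kappa)-\rho(\kapp'))(e(\kappa)-e(\kappa'))>0$. By Lemma \ref{lem_mono}, $e(\kappa)$ is strictly increasing.

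Finally, let $n\in\mathcal P$ have energy $e(\kappa)$. Then $S[n]-S[n^\kappa]=F_{\rho(\kappa)}[n]-F_{\rho(\kappa)}[n^\kappa]\le0$, with equality exactly for the translates of $n^\kappa$.
\end{proof}

\subsection{Proof of nonlinear stability (Theorem \ref{thm_stab})}\ \\

By Yudovich's theorem \cite{Yud}, each $\omega_0\in L^\infty(\T)$ with zero mean generates a unique global bounded weak solution of \eqref{euler}. It is transported by a measure-preserving flow, and
\begin{equation}\label{cons}
E[\omega(t)]=E[\omega_0],\qquad\int h(\omega(t))=\int h(\omega_0)\quad\text{for every continuous }h:\R\to\R.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_stab}]
Write $\lambda=\lambda_\kappa$ and $\rho=\rho(\kappa)$. For $\omega\in L^p$ with zero mean, define a pair $N[\omega]$ of positive functions by
\[
N_\pm[\omega]=\frac{\sqrt{\omega^2+\lambda^2}\pm\omega}{2\rho}.
\]
Then $\rho\,(N_+[\omega]-N_-[\omega])=\omega$, and $N[\omega_\kappa]=n^\kappa$ by \eqref{nkappa}. The quantities
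\begin{equation}\label{three}
\int N_+[\omega]=\int N_-[\omega],\qquad F_\rho[N[\omega]],\qquad\|\omega\|_{L^p}
\end{equation}
are continuous in $\omega\in L^p$. By \eqref{cons}, they are conserved by \eqref{euler}.

Suppose that the theorem fails. Then there are $\varepsilon_0>0$, initial data converging to $\omega_\kappa$ in $L^p$, and times $t_j$ such that the values $\omega^j$ of the corresponding solutions at time $t_j$ satisfy
\begin{equation}\label{far}
\inf_{\tau\in\T}\|\omega^j(\cdot+\tau)-\omega_\kappa\|_{L^p}\ge\varepsilon_0.
\end{equation}
The quantities \eqref{three} for $\omega^j$ converge to those for $\omega_\kappa$. Since $n^\kappa\in\mathcal S_\rho$ by Theorem \ref{thm_uniq}, the sequence $N[\omega^j]$ satisfies the assumptions of Theorem \ref{thm_cpt}. So a subsequence converges weakly in $L^p$ to an element of $\mathcal S_\rho$, which is $n^\kappa(\cdot+\tau)$ for some $\tau$.

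It follows that $\omega^j\rightharpoonup\omega_\kappa(\cdot+\tau)$ in $L^p$. The $L^p$ norms converge as well, so the convergence is strong by uniform convexity. This contradicts \eqref{far}.
\end{proof}

\section{Existence and properties of maximizers}\label{sec_ex}

\subsection{Variational problem for the stream function}\ \\

For $\psi\in H^1(\T)$, we set
\[
I_\rho[\psi]=\log\int e^\psi+\log\int e^{-\psi}-\frac1{2\rho}\int|\nabla\psi|^2,\qquad\mathcal N_\pm[\psi]=\frac{e^{\pm\psi}}{\int e^{\pm\psi}}.
\]
Neither $I_\rho[\psi]$ nor the pair $\mathcal N[\psi]\in\mathcal P$ changes when a constant is added to $\psi$. The next lemma is the usual duality (cf. \cite{CLMP}).

\begin{lem}\label{lem_dual}
For every $\rho>0$, we have $\sup_{\mathcal P}F_\rho=\sup_{H^1}I_\rho$ and
\[
\mathcal S_\rho=\{\mathcal N[\psi]\ |\ \psi\text{ is a maximizer of }I_\rho\}.
\]
\end{lem}

\begin{proof}
For $n\in\mathcal P$ and $\psi\in H^1$, completing the square gives
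\begin{equation}\label{square}
\rho E[n_+-n_-]\ge\int(n_+-n_-)\psi-\frac1{2\rho}\int|\nabla\psi|^2,
\end{equation}
with equality for $\psi=\psi_n:=\rho\,\mathcal G[n_+-n_-]$. We take this $\psi$ and apply \eqref{gibbs} to $(n_+,\psi_n)$ and $(n_-,-\psi_n)$. The result is $F_\rho[n]\le I_\rho[\psi_n]$, with equality only if $n=\mathcal N[\psi_n]$. Conversely, for any $\psi$, the pair $\mathcal N[\psi]$ gives equality in \eqref{gibbs}, so \eqref{square} yields $F_\rho[\mathcal N[\psi]]\ge I_\rho[\psi]$. Both claims follow from these two inequalities.
\end{proof}

We call $\psi$ \textit{normalized} if $\int e^\psi=\int e^{-\psi}$. This can always be arranged by adding a constant.

\begin{prop}\label{prop_ex}
If $0<\rho<8\pi$, then $I_\rho$ has a maximizer. For any $\rho>0$, a normalized maximizer $\psi$ is smooth and solves \eqref{SP}, where $\lambda$ is determined by
\begin{equation}\label{lamrho}
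\rho=\frac\lambda2\int\cosh\psi.
\end{equation}
Moreover, every smooth $\varphi$ with $\int e^\psi\varphi=\int e^{-\psi}\varphi=0$ satisfies
\begin{equation}\label{second}
\int|\nabla\varphi|^2\ge\lambda\int\varphi^2\cosh\psi.
\end{equation}
\end{prop}

\begin{proof}
For $\rho<8\pi$, Lemma \ref{lem_MT} shows that $I_\rho$ is bounded above and that a maximizing sequence with zero mean is bounded in $H^1$. By \eqref{MT}, its exponentials are bounded in $L^2$. Hence $\int e^{\pm\psi}$ passes to the limit along a subsequence that converges weakly in $H^1$ and almost everywhere. The limit is a maximizer.

The first variation gives $-\Delta\psi=\rho\,(\mathcal N_+[\psi]-\mathcal N_-[\psi])$. For normalized $\psi$, this is \eqref{SP} with \eqref{lamrho}. The right-hand side lies in every $L^r$ with $r<\infty$, so $\psi$ is smooth by elliptic regularity. For $\varphi$ as in the statement, the second variation is
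\[
\int\big(\mathcal N_+[\psi]+\mathcal N_-[\psi]\big)\varphi^2-\frac1\rho\int|\nabla\varphi|^2\le0,
\]
which is \eqref{second}.
\end{proof}

\subsection{Every maximizer is even and monotone.}\ \\

We say that a smooth function $\psi$ on $\T$ satisfies the \textit{monotonicity condition} if
\begin{equation}\label{mono}
\begin{aligned}
&\psi(-x,y)=\psi(x,y)=\psi(x,-y),\\
&\psi_x\le0\ \text{ for }0<x<a/2,\qquad\psi_y\le0\ \text{ for }0<y<b/2.
\end{aligned}
\end{equation}

\begin{prop}\label{prop_sym}
Let $\psi$ be a normalized maximizer of $I_\rho$ that attains its maximum at the origin. Then $\psi$ satisfies \eqref{mono}.
\end{prop}

\begin{proof}
We use polarization, as in \cite{BrS,BWW}. For $0<c<a/2$, let $\sigma(x,y)=(2c-x,y)$ and $H=\{c-a/2<x<c\}\subset\T$. The reflection $\sigma$ fixes both boundary circles of $H$ and exchanges $H$ with the other half of $\T$. Define
\[
\psi^c=\max\{\psi,\psi\circ\sigma\}\ \text{ on }H,\qquad\psi^c=\min\{\psi,\psi\circ\sigma\}\ \text{ on }\T\setminus H.
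\]
This function is Lipschitz. It has the same distribution function and the same Dirichlet integral as $\psi$. So it is again a normalized maximizer, and by Proposition \ref{prop_ex} it is a smooth solution of \eqref{SP}.

On $H$, the function $\psi^c-\psi^c\circ\sigma=|\psi-\psi\circ\sigma|$ is therefore a non-negative solution of a linear equation $\Delta d+Vd=0$ with bounded $V$. By the strong maximum principle, it is either identically zero or strictly positive. The set $H$ is connected and contains the maximum point of $\psi$. Thus in both cases
\[
\psi\ge\psi\circ\sigma\quad\text{on }H.
\]
In particular $\psi(c-s,y)\ge\psi(c+s,y)$ for small $s>0$, so $\psi_x(c,y)\le0$.

Letting $c\to0$ gives $\psi(x,y)\ge\psi(-x,y)$ for $-a/2<x<0$. Letting $c\to a/2$ gives the same inequality for $0<x<a/2$. Hence $\psi$ is even in $x$. The variable $y$ is treated in the same way.
\end{proof}

\section{Compactness}\label{sec_cpt}

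\begin{proof}[Proof of Theorem \ref{thm_cpt}]
Along a subsequence, $n^j_\pm\rightharpoonup n_\pm$ in $L^p(\T)$. The limits are non-negative and have unit mass, so $n\in\mathcal P$. Since $p>1$, the embedding $L^p(\T)\subset H^{-1}(\T)$ is compact, and therefore
\[
E[n_+^j-n_-^j]\to E[n_+-n_-].
\]
The entropy is concave and strongly continuous on the pairs of non-negative functions in $L^p$. Hence it is weakly upper semicontinuous there. We conclude that $F_\rho[n]\ge\lim_jF_\rho[n^j]=\sup_{\mathcal P}F_\rho$, so $n\in\mathcal S_\rho$.
\end{proof}

\section{Uniqueness of the sinh-Poisson dipole}\label{sec_uniq}

\subsection{Classification of monotone solutions}\ \\

The following theorem plays the role that the Amick--Fraenkel theorem plays in \cite{Choi}. It does not assume any variational property.

\begin{thm}\label{thm_class}
Let $\lambda>0$, and let $\psi\not\equiv0$ be a smooth solution of \eqref{SP} on $\T$ that satisfies \eqref{mono}. Then $(\psi,\lambda)$ has the form \eqref{sep} for some $\kappa>0$ and $m_1,m_2\ge0$ with $0<m_1+m_2<1$. Moreover,
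\begin{equation}\label{periods}
\big(m_1=0\ \text{ or }\ 4\eK(m_1)=\kappa a\big)\qquad\text{and}\qquad\big(m_2=0\ \text{ or }\ 4\eK(m_2)=\kappa b\big).
\end{equation}
\end{thm}

Throughout the proof, $w$ and $\Theta$ are as in \eqref{theta}. The derivatives $w_x$ and $w_y$ solve the linearized equation
\begin{equation}\label{lin}
\Delta\varphi+\lambda\cosh(2w)\,\varphi=0.
\end{equation}
By \eqref{mono} and the strong maximum principle, either $w_x\equiv0$, or $w_x<0$ on the whole cylinder $\{0<x<a/2\}$. The same alternative holds for $w_y$. The main case is
\begin{equation}\label{strict}
w_x<0\ \text{ on }\{0<x<a/2\},\qquad w_y<0\ \text{ on }\{0<y<b/2\}.
\end{equation}
We write $Q=(0,a/2)\times(0,b/2)$.

\subsection{A third-order Jacobi field separates the variables.}\ \\

\begin{prop}\label{prop_sepa}
Under the assumptions of Theorem \ref{thm_class} and \eqref{strict}, we have $\Theta_{xy}=0$ in $Q$.
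\end{prop}

\begin{proof}
Let $\partial_z=\frac12(\partial_x-i\partial_y)$, $\partial_{\zb}=\frac12(\partial_x+i\partial_y)$ and $\mu=\lambda/8$. Then \eqref{SP} and \eqref{lin} become
\begin{equation}\label{cplx}
w_{z\zb}=-\mu\sinh2w,\qquad\varphi_{z\zb}=-2\mu\cosh(2w)\,\varphi.
\end{equation}

\medskip
\noindent$\bullet$ Step 1 - The Jacobi field:

Define
\[
Y=w_{zzz}-2w_z^3,\qquad Z=\cosh(2w)\,w_{zz}-\sinh(2w)\,w_z^2.
\]
Using the first equation in \eqref{cplx}, we compute
\begin{align}
Y_{\zb}&=-\mu(\sinh2w)_{zz}+6\mu\sinh(2w)\,w_z^2=-2\mu Z,\label{Yzb}\\
Z_z&=\cosh(2w)\,Y,\label{Zz}\\
Z_{\zb}&=2w_{\zb}\big(\sinh(2w)\,w_{zz}-\cosh(2w)\,w_z^2\big)-2\mu w_z.\label{Zzb}
\end{align}
By \eqref{Yzb} and \eqref{Zz}, $Y_{z\zb}=-2\mu\cosh(2w)Y$. So the real and imaginary parts of $Y$ solve \eqref{lin}.

\medskip
\noindent$\bullet$ Step 2 - It is generated by translations:

The real part
\[
\operatorname{Re}Y=\tfrac18\big(w_{xxx}-3w_{xyy}-2w_x^3+6w_xw_y^2\big)
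\]
is odd in $x$. By periodicity, it vanishes on the boundary of the cylinder $\{0<x<a/2\}$. On this cylinder, $-w_x$ is a positive Dirichlet eigenfunction of $-\Delta-\lambda\cosh2w$ with eigenvalue $0$. Hence $0$ is the first Dirichlet eigenvalue, and it is simple. So $\operatorname{Re}Y$ is a multiple of $w_x$. In the same way, $\operatorname{Im}Y$ is odd in $y$ and is a multiple of $w_y$.

Thus there are real constants $A$ and $\beta$ such that
\begin{equation}\label{third}
w_{zzz}-2w_z^3=Aw_z+2\mu\beta\,w_{\zb}\qquad\text{on }\T.
\end{equation}
Applying $\partial_{\zb}$ and using \eqref{Yzb}, we obtain the second-order relation
\begin{equation}\label{secondorder}
Z+\beta\,w_{\zb\zb}=\frac A2\sinh2w.
\end{equation}

\medskip
\noindent$\bullet$ Step 3 - The constant $\beta$ satisfies $\beta^2=1$:

We apply $\partial_{\zb}$ to \eqref{secondorder}. We use \eqref{Zzb} for $Z_{\zb}$ and the complex conjugate of \eqref{third} for $w_{\zb\zb\zb}$. This gives
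\begin{equation}\label{X}
\mu(1-\beta^2)\,w_z=X\,w_{\zb},
\end{equation}
where $X$ is the smooth function
\[
X=\sinh(2w)\,w_{zz}-\cosh(2w)\,w_z^2+\beta w_{\zb}^2+\frac A2(\beta-\cosh2w).
\]
On the segment $\{0<x<a/2,\ y=0\}$ we have $w_y=0$ and $w_x\ne0$. So $w_z=w_{\zb}\ne0$ there, and $X=\mu(1-\beta^2)$. On the segment $\{x=0,\ 0<y<b/2\}$ we have $w_z=-w_{\zb}\ne0$, and $X=-\mu(1-\beta^2)$. Both segments end at the origin, where $X$ is continuous. Hence $\beta^2=1$.

\medskip
\noindent$\bullet$ Step 4 - The sign of $\beta$:

We have $\operatorname{Im}w_{zz}=-\frac12w_{xy}=-\operatorname{Im}w_{\zb\zb}$ and $\operatorname{Im}w_z^2=-\frac12w_xw_y$. So the imaginary part of \eqref{secondorder} is
\begin{equation}\label{imag}
(\cosh2w-\beta)\,w_{xy}=\sinh(2w)\,w_xw_y.
\end{equation}
Suppose that $\beta=1$. Then
\[
\sinh(w)\,w_{xy}=\cosh(w)\,w_xw_y
\]
wherever $w\ne0$. This set is dense in $Q$ by \eqref{strict}, so the identity holds in all of $Q$. Integrating \eqref{SP} and using evenness gives $\int_Q\sinh2w=0$, so $w$ vanishes at some point of $Q$. At that point $w_xw_y=0$, which contradicts \eqref{strict}.

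Therefore $\beta=-1$, and \eqref{imag} becomes $w_{xy}=\tanh(w)\,w_xw_y$. Since $\Theta_x=w_x/\cosh w$, we conclude that
\[
\Theta_{xy}=\frac{w_{xy}-\tanh(w)\,w_xw_y}{\cosh w}=0.\qedhere
\]
\end{proof}

\subsection{Each variable obeys the pendulum equation.}\ \\

\begin{proof}[Proof of Theorem \ref{thm_class}]
First assume \eqref{strict}. By Proposition \ref{prop_sepa}, $\Theta=f(x)+g(y)$ on $\overline Q$, where $f,g$ are smooth and $f',g'<0$ in the interior. So we may use $(f,g)$ as coordinates on $Q$. They range over an open rectangle. In these coordinates, the function $P=(f')^2+(g')^2+\lambda$ satisfies
\begin{equation}\label{Pder}
\partial_fP=2f'',\qquad\partial_gP=2g'',\qquad\partial_f\partial_gP=0.
\end{equation}
Equation \eqref{eqtheta} becomes $(\partial_f+\partial_g)P=-2P\tan(f+g)$. Integrating along the segments on which $f-g$ is constant, we get
\[
P=\cos(f+g)\,h(f-g)
\]
for a smooth positive function $h$ on an interval. The last identity in \eqref{Pder} now says that $h''+h=0$. Hence $h(s)=\kappa^2\cos(s-s_0)$ for some $\kappa>0$, and we can choose $s_0$ so that $|s-s_0|<\pi/2$ on that interval.

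We replace $f$ by $f-s_0/2$ and $g$ by $g+s_0/2$, which does not change $\Theta$. Then
\begin{equation}\label{Pfin}
P=\kappa^2\cos(f+g)\cos(f-g)=\kappa^2(1-\sin^2f-\sin^2g).
\end{equation}
Since $P\ge\lambda>0$, the inequalities $|f\pm g|<\pi/2$ persist on $\overline Q$. So $|f|,|g|<\pi/2$. By \eqref{Pder} and \eqref{Pfin},
\[
f''=-\kappa^2\sin f\cos f,\qquad g''=-\kappa^2\sin g\cos g.
\]

By evenness and periodicity, $f'(0)=f'(a/2)=0$. Since $f'<0$ in between, we must have $f(0)>0$. Thus $f(x)=\Phi_{m_1}(\kappa x)$ with $m_1=\sin^2f(0)\in(0,1)$. The first positive zero of $f'$ is $2\eK(m_1)/\kappa$, so $4\eK(m_1)=\kappa a$. In the same way, $g(y)=\Phi_{m_2}(\kappa y)$ with $4\eK(m_2)=\kappa b$. Evaluating \eqref{Pfin} at the origin gives $\lambda=\kappa^2(1-m_1-m_2)$, and in particular $m_1+m_2<1$. This proves \eqref{sep} on $Q$, and by evenness on $\T$.

It remains to treat the cases where \eqref{strict} fails. The only constant solution of \eqref{SP} is zero, so exactly one of $w_x,w_y$ vanishes identically. Say $w_y\equiv0$, the other case being the same. Then $\Theta=f(x)$, and \eqref{eqtheta} gives $P'=2f'f''=-2Pf'\tan f$. Hence $P=\kappa^2\cos^2f$ for some $\kappa>0$, and $f''=-\kappa^2\sin f\cos f$. We conclude as before, with $g\equiv0$ and $m_2=0$.
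\end{proof}

\subsection{Proof of uniqueness theorem (Theorem \ref{thm_uniq})}\ \\

We need one identity for the bars. Let $\psi$ be given by \eqref{sep} with $m_2=0$, and let $f=\Phi_{m_1}(\kappa x)$. We have $f''=-\kappa^2\sin f\cos f$, $(f')^2=\kappa^2\cos^2f-\lambda$ and $\cosh\psi=2\sec^2f-1$. A direct computation then gives
\begin{equation}\label{ground}
(\sec f)''+\lambda\cosh\psi\,\sec f=\kappa^2\sec f.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_uniq}]
Let $\rho>0$, and let $\psi$ be a normalized maximizer of $I_\rho$. After a translation, $\psi$ solves \eqref{SP} and satisfies \eqref{mono}, by Propositions \ref{prop_ex} and \ref{prop_sym}. By Theorem \ref{thm_class}, one of the following cases occurs.

\medskip
\noindent$\bullet$ Case 1: $\psi\equiv0$.

Here $\lambda=2\rho/(ab)$ by \eqref{lamrho}. Taking $\varphi=\cos(2\pi x/a)$ in \eqref{second} gives $\lambda\le(2\pi/a)^2$, that is, $\rho\le\rho_0$.

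\medskip
\noindent$\bullet$ Case 2: $m_1>0$ and $m_2=0$.

The function $\varphi=\sec f(x)\cos(2\pi y/b)$ is admissible in \eqref{second}, since its mean in $y$ is zero. By \eqref{ground},
\[
0\le\int|\nabla\varphi|^2-\lambda\int\varphi^2\cosh\psi=\Big(\frac{4\pi^2}{b^2}-\kappa^2\Big)\int\varphi^2.
\]
So $\kappa\le2\pi/b$. Also $\kappa=4\eK(m_1)/a>2\pi/a$ by \eqref{periods}. Hence \eqref{fit} holds and $\psi=\psi_\kappa$.

\medskip
\noindent$\bullet$ Case 3: $m_1=0$ and $m_2>0$.

The argument of Case 2 with $x$ and $y$ exchanged gives $2\pi/b<\kappa\le2\pi/a$. This is impossible because $a\ge b$.

\medskip
\noindent$\bullet$ Case 4: $m_1>0$ and $m_2>0$.

Then \eqref{periods} gives $\kappa>2\pi/b$ and \eqref{fit}, while $m_1+m_2<1$ gives $\kappa<\kappa_*$. So again $\psi=\psi_\kappa$.

\medskip
In Cases 2 and 4, \eqref{lamrho} says that $\rho=\rho(\kappa)$. By Lemma \ref{lem_mono}, this forces $\rho_0<\rho<8\pi$ and determines $\kappa$.

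We have shown that, up to a translation, the only possible normalized maximizer is $0$ for $\rho\le\rho_0$, and $\psi_\kappa$ with $\rho(\kappa)=\rho$ for $\rho_0<\rho<8\pi$. There is none for $\rho\ge8\pi$. For $\rho<8\pi$ a maximizer exists by Proposition \ref{prop_ex}, so these candidates are maximizers. Lemma \ref{lem_dual} completes the proof.
\end{proof}

\appendix

\section{Proof of the instability in Remark \ref{rem_bar}}\label{app}

The statement is an instance of the instability of shear flows with inflection points studied by Lin \cite{Lin}. We include a short proof for the present case.

Let $\psi=\psi(x)$ be the bar with $4\eK(m_1)=\kappa a$, and assume that $\kappa>\alpha:=2\pi/b$. Set $U=-\psi'$ and $V=\lambda\cosh\psi$. The linearization of \eqref{euler} at this flow is
\[
\partial_t\eta+U\,\partial_y\big(\eta-V\mathcal G[\eta]\big)=0.
\]
It has a solution with $\mathcal G[\eta]=e^{\gamma t+i\alpha y}\phi(x)$ and $\gamma>0$ provided that
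\begin{equation}\label{ray}
(L_\gamma-iB_\gamma)\phi=0,\qquad L_\gamma=-\partial_x^2+\alpha^2-\frac{\alpha^2U^2V}{\gamma^2+\alpha^2U^2},\qquad B_\gamma=\frac{\alpha\gamma UV}{\gamma^2+\alpha^2U^2}.
\end{equation}
The operator $L_\gamma$ preserves parity in $x$, and multiplication by $B_\gamma$ reverses it. The function $U$ is odd, positive on $(0,a/2)$, and solves $U''+VU=0$. Hence $-\partial_x^2-V\ge0$ on odd periodic functions, and so $L_\gamma\ge\alpha^2$ on them.

On real even periodic functions, consider the self-adjoint operator
\[
M_\gamma=L_\gamma+B_\gamma L_\gamma^{-1}B_\gamma,
\]
where the inverse is taken on odd functions. It has compact resolvent, and its lowest eigenvalue is continuous in $\gamma>0$. This eigenvalue is positive for large $\gamma$.

As $\gamma\to0$, the last term of $L_\gamma$ tends to $-V$ and $B_\gamma$ tends to $0$, both boundedly and almost everywhere. By \eqref{ground},
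\[
\int_0^a(M_\gamma\sec f)\sec f\,dx\to(\alpha^2-\kappa^2)\int_0^a\sec^2f\,dx<0.
\]
So for some $\gamma>0$ there is an even $\phi_0\ne0$ with $M_\gamma\phi_0=0$. Then $\phi=\phi_0+iL_\gamma^{-1}B_\gamma\phi_0$ solves \eqref{ray}, and it gives an exponentially growing mode. \qed

\end{document}
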